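\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\f}{\mathfrak f}
\newcommand{\m}{\mathfrak m}
\newcommand{\D}{\mathcal D}
\newcommand{\A}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\sech}{sech}
\numberwithin{equation}{section}

\begin{document}

\title[A sharp criterion for the regularity of geodesics]{A sharp first-bracket criterion for the $C^1$ regularity of Carnot--Carath\'eodory geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a length minimizer in a smooth Carnot--Carath\'eodory space is of class $C^{1,\alpha}$ near every point where the horizontal distribution and its first brackets span a subspace of codimension at most one. The dimension, the rank and the step are arbitrary, and analyticity is not assumed. The criterion is sharp: in every larger codimension there are minimizers with discontinuous velocity, already for rank two in $\R^4$.
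\end{abstract}

\maketitle

\section{Introduction}

Let $X_1,\dots,X_r$, $r\ge2$, be smooth, pointwise linearly independent vector fields on a connected $n$-manifold $M$. Denote by $\D^j(p)\subseteq T_pM$ the span of their brackets of length at most $j$. We assume H\"ormander's condition, that is, $\D^s(p)=T_pM$ for some $s$, and we call the least such $s$ the \emph{step at $p$}. A Lipschitz curve $\gamma$ is \emph{horizontal}, with \emph{control} $u$, if $\dot\gamma=\sum_iu_iX_i(\gamma)$ a.e. Its length is $L(\gamma)=\int|u|\,dt$. It is a \emph{length minimizer} if no horizontal curve with the same endpoints is shorter, and it is \emph{parametrized by arclength} if $|u|=1$ a.e.

Where $\D^2=TM$, minimizers parametrized by arclength are smooth. In general they have no corners \cite{LM,HL}, and Monti, Pigati and Vittone \cite{MPV} proved that they have at least one tangent line at every point. The latter authors obtained the line from the smallness of an excess along a sequence of scales, and proposed this as the beginning of a regularity theory in the style of De Giorgi.

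The continuity of the velocity has been proved under restrictions on the step or under analyticity. It holds in rank two and step at most four \cite{BCJPS}, for analytic structures in dimension three \cite{BFPR}, and for analytic metabelian structures of rank two \cite{LPS}. Le Donne and Lokutsievskiy \cite{LL} recently proved $C^{1,1/8}$ regularity for every minimizer having no abnormal covector that annihilates $\D^5$ along it, and hence in step at most five.

Some restriction is necessary. Nonsmooth minimizers were found in \cite{CJMRSSS,RSS}, and the H\"older exponent of the velocity can be arbitrarily small \cite{CLN2}. As reported in \cite{LL}, Wang and Zelenko have constructed a minimizer with discontinuous velocity. Further examples are announced in \cite{LL}, one of them of rank $5$ in $\R^8$.

Our main result puts no restriction on the step. Its hypothesis involves only the first derivatives of the vector fields at one point.

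\begin{theorem}\label{main}
Let $\gamma:[0,T]\to M$ be a length minimizer parametrized by arclength, and let $t_0\in[0,T]$. Assume that
\[
\dim\D^2(\gamma(t_0))\ge n-1 .
\]
Then $\gamma$ is of class $C^{1,\alpha}$ in a neighborhood of $t_0$ in $[0,T]$, where $\alpha=1/(6s+1)$ and $s$ is the step at $\gamma(t_0)$.
\end{theorem}

The theorem applies to every distribution of corank one. In particular it removes analyticity from the $C^1$ theorem of \cite{BFPR}. It also applies to distributions of arbitrarily large corank, and to every rank-two structure in dimension four for which $X_1,X_2,[X_1,X_2]$ are independent. This last class contains the minimizer of \cite{CLN1}, which is $C^{1,1/2}$ and no better. We do not claim that our value of $\alpha$ is optimal. The hypothesis, however, cannot be weakened.

\begin{theorem}\label{sharp}
Let $2\le r\le k\le r(r+1)/2$ and $n\ge k+2$. There is a smooth structure of rank $r$ on $\R^n$, with $\dim\D^2(0)=k$, which has a length minimizer parametrized by arclength whose velocity is discontinuous as it passes through $0$. In particular, this happens for $r=2$ and $n=4$.
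\end{theorem}

Thus the codimension of $\D^2$ at a point decides what can be guaranteed there. Minimizers are smooth in codimension $0$, they are $C^{1,\alpha}$ in codimension $1$, and they need not be $C^1$ in any codimension $\ge2$. The structures in Theorem \ref{sharp} are not analytic.

Theorem \ref{main} is deduced from the decay of an excess. For an interval $K$, let $u_K$ be the mean of the control on $K$ and set
\[
\Exc(\gamma;K):=\Big(\frac1{|K|}\int_K|u-u_K|^2\,dt\Big)^{1/2}.
\]
This quantity dominates the excess of \cite{MPV}, which measures the distance of $u$ from a hyperplane. We show that $\Exc(\gamma;K)\le C|K|^\alpha$ for \emph{all} short intervals $K$ near $t_0$.

The proof follows the cut-and-correct scheme of \cite{LM,HL,MPV}. The one direction missed by $\D^2$ is detected by an abnormal covector. Let $q$ be the least step along the curve. An error of size $e$ can be corrected at the cost $e^{1/q}$, as in \cite{LZ,LL}. A modification at scale $\rho$ may cause an error $\rho^q$ in the missing direction, which is exactly too large. The new observation is that the leading part of this error almost vanishes on the subalgebra generated by the directions in which the curve actually moves (Section \ref{sec:cov}). If the competitor uses only these directions, all errors of degree at least three become cheap. So $\gamma$ is an almost minimizer for a problem of step two, with a power rate (Section \ref{sec:cor}), and the decay follows (Section \ref{sec:proof}). Theorem \ref{sharp} is proved in Section \ref{sec:ex}, which is independent of the rest.

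\section{The abnormal covector and the directions of a minimizer}\label{sec:cov}

Let $\gamma$ and $t_0$ be as in Theorem \ref{main}. Let $I\subseteq[0,T]$ be a compact interval, a neighborhood of $t_0$, along which $\dim\D^2\ge n-1$.

We use the classical first and second order necessary conditions; see \cite[Chapter 12]{ABB} or \cite[Chapter 20]{AS}. Either $\gamma|_I$ is a normal extremal, and hence smooth, or there is a nowhere vanishing Lipschitz covector $\lambda(t)\in T^*_{\gamma(t)}M$ that annihilates $\D^2(\gamma(t))$ (the Goh condition) and satisfies
\begin{equation}\label{adj}
\frac d{dt}\langle\lambda,Y(\gamma)\rangle=\sum_iu_i\langle\lambda,[X_i,Y](\gamma)\rangle
\end{equation}
for every smooth vector field $Y$. We may assume the second alternative. Then $\D^2(\gamma(t))=\ker\lambda(t)$ for all $t\in I$.

Shrinking $I$, we arrange the following. The set $\gamma(I)$ lies in a coordinate chart. The fields $X_1,\dots,X_r$, together with a fixed collection of brackets $[X_i,X_j]$, form a basis of $\D^2$ along $\gamma(I)$. A constant vector $N$ satisfies $\langle\lambda(t),N\rangle\ne0$ on $I$.

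Let $q$ be the minimum of the step along $\gamma(I)$. Then $3\le q\le s$, and
\begin{equation}\label{flag}
\D^{q-1}(\gamma(t))=\D^2(\gamma(t))=\ker\lambda(t)\qquad\text{for all }t\in I .
\end{equation}
Until the end of Section \ref{sec:proof}, the constants in $C$, $O(\cdot)$ and $\lesssim$ depend only on the data fixed so far.

Let $\f=\f_1\oplus\dots\oplus\f_q$ be the free nilpotent Lie algebra of step $q$ over $\f_1=\R^r$. We give it an $O(r)$-invariant scalar product for which the layers are orthogonal. Let $\delta_\rho$ be its dilations and $F$ its simply connected group. We regard $Z=Z_1+\dots+Z_q\in\f$ as a Lie polynomial, and write $Z^X$ for the vector field obtained by evaluating it on $X_1,\dots,X_r$.

For a bounded control $v:[0,1]\to\R^r$, set $V(t)=\int_0^tv$, and let $S(v)\in F$ be the endpoint of the solution of $\dot g=gv$, $g(0)=1$. The components of $\log S(v)$ in $\f_1$ and in $\f_2=\Lambda^2\R^r$ are the \emph{mean} $V(1)$ and the \emph{area}
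\[
\A(v):=\frac12\int_0^1V\wedge v\,dt .
\]
All components are linear combinations of iterated integrals of $v$. Changing one factor at a time and integrating by parts, we get
\begin{equation}\label{lip}
|\log S(v)-\log S(v')|\lesssim\sup|V-V'|\qquad\text{if }\|v\|_{L^1},\|v'\|_{L^1}\le2 .
\end{equation}

Given $J=[a,a+\rho]\subseteq I$, we use the notation
\[
p:=\gamma(a),\qquad u^J(t):=u(a+\rho t),\qquad U(t):=\int_0^tu^J ,
\]
and $\nu(Z):=\langle\lambda(a),Z^X(p)\rangle$ for $Z\in\f_q$.

\begin{lemma}\label{dir}
For every $J$ there is a subspace $W\subseteq\R^r$, with orthogonal projection $\pi$, such that:
\begin{itemize}
\item[(i)] $\sup_{[0,1]}|U-\pi U|\lesssim\rho^{1/2}$;
\item[(ii)] $|\nu(Z)|\lesssim\rho^{1/2}|Z|$ for every $Z\in\f_q$ in the subalgebra generated by $W$.
\end{itemize}
\end{lemma}

\begin{proof}
Define $B:\R^r\to\f_{q-1}^*$ by $Bv:=\nu([v,\cdot\,])$. For $E\in\f_{q-1}$ with $|E|\le1$, the function $\langle\lambda,E^X(\gamma)\rangle$ vanishes on $I$ by \eqref{flag}. Integrate \eqref{adj} from $a$ to $a+\rho t$. Since $\lambda$ and $\gamma$ are Lipschitz, we obtain
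\[
0=\rho\,\nu([U(t),E])+O(\rho^2).
\]
Hence $|BU(t)|\lesssim\rho$. Let $W$ be the span of the eigenvectors of $B^*B$ with eigenvalue at most $\rho$. Then $\rho^{1/2}|U-\pi U|\le|BU|$, which gives (i).

An element $Z$ as in (ii) can be written as $\sum_i[w_i,E_i]$, where $(w_i)$ is an orthonormal basis of $W$ and $E_i\in\f_{q-1}$ satisfy $|E_i|\lesssim|Z|$. The constant does not depend on $W$, by $O(r)$-invariance. Since $|Bw_i|\le\rho^{1/2}$, (ii) follows.
\end{proof}

\section{Correction devices}\label{sec:cor}

We use three corrections. The first is performed far from $J$, and handles errors in any direction.

\begin{lemma}\label{far}
Let $\rho$ and $e$ be small. If a horizontal curve $\sigma$ with $L(\sigma)\lesssim\rho$ joins $\gamma(a)$ to a point $y$ with $|y-\gamma(a+\rho)|\le e$, then
\[
\rho\le L(\sigma)+Ce^{1/q}.
\]
\end{lemma}

\begin{proof}
The set of times in $I$ at which the step is $q$ is open and nonempty. Fix two such times $t_1<t_2$. If $\rho<t_2-t_1$, then $a+\rho\le t_2$ or $a\ge t_1$.

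In the first case, follow $\sigma$ and then the control $u|_{[a+\rho,t_2]}$. By Gronwall's lemma we arrive within coordinate distance $Ce$ of $\gamma(t_2)$. By the ball--box estimate \cite{NSW} we reach $\gamma(t_2)$ with an extra length $Ce^{1/q}$. The minimality of $\gamma|_{[a,t_2]}$ gives the claim.

In the second case, start at $\gamma(a+\rho)$ and run the control of $\sigma$ backwards. We arrive within $Ce$ of $\gamma(a)$, and conclude in the same way at $t_1$.
\end{proof}

The second correction is performed at $p$. Together with the first, it removes all constraints of degree at least three.

\begin{proposition}\label{red}
Let $\rho$ be small, and let $W,\pi$ be given by Lemma \ref{dir}. If a bounded control $\tilde u:[0,1]\to W$ has the same mean and the same area as $\pi u^J$, then
\[
\|\tilde u\|_{L^2}^2\ge1-C\rho^{1/(2q)} .
\]
\end{proposition}

\begin{proof}
We may assume that $\|\tilde u\|_{L^2}\le1$.

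\emph{Step 1.} Define $Z,Z'\in\f$ by
\[
e^Z=S(u^J)S(\tilde u)^{-1},\qquad e^{Z'}=S(\pi u^J)S(\tilde u)^{-1}.
\]
Both are bounded. The element $Z'$ lies in the subalgebra generated by $W$, and $Z'_1=Z'_2=0$. By \eqref{lip} and Lemma \ref{dir}(i), $|Z-Z'|\lesssim\rho^{1/2}$. Lemma \ref{dir}(ii) therefore gives
\begin{equation}\label{Z}
|Z_1|+|Z_2|+|\nu(Z_q)|\lesssim\rho^{1/2}.
\end{equation}

\emph{Step 2.} We factor $e^Z$ into an element that almost fixes $p$ and a small element. Let $\m\subseteq\f_1\oplus\f_2$ be spanned by $\f_1$ and the brackets chosen in Section \ref{sec:cov}. The map $m\mapsto m^X(p)$ is an isomorphism of $\m$ onto $\D^2(p)$, with uniformly bounded inverse. Define a linear projection $P:\f\to\m$ by requiring that
\[
(\delta_\rho Y)^X(p)-(\delta_\rho PY)^X(p)\in\R N .
\]
It is the identity on $\f_1$. For $Y\in\f_j$ with $j\ge2$, the two components of $PY$ are $O(\rho^{j-1}|Y|)$ and $O(\rho^{j-2}|Y|)$. Hence
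\begin{equation}\label{P}
|PY|\lesssim|Y_1|+|Y_2|+\rho|Y|\qquad\text{for all }Y\in\f .
\end{equation}

For $m\in\m$, the Baker--Campbell--Hausdorff formula reads
\[
\log(e^Ze^{-m})=Z-m-\tfrac12[Z_1,m_1]+R(Z,m),
\]
where $R$ is a polynomial map with values in $\f_3\oplus\dots\oplus\f_q$ and $R(Z,0)=0$. Consider the map
\[
m\longmapsto m+P\log(e^Ze^{-m})=PZ-\tfrac12P[Z_1,m_1]+PR(Z,m).
\]
By \eqref{Z} and \eqref{P}, its value at $0$ and its Lipschitz constant on the unit ball of $\m$ are $O(\rho^{1/2})$. So it has a fixed point $m=O(\rho^{1/2})$. Setting $\Theta:=\log(e^Ze^{-m})$, we have
\[
S(u^J)=e^\Theta e^mS(\tilde u),\qquad P\Theta=0,\qquad|\Theta-Z|\lesssim\rho^{1/2}.
\]
Since $P\Theta=0$, the vector $(\delta_\rho\Theta)^X(p)$ is a multiple of $N$. By \eqref{flag}, its pairing with $\lambda(a)$ is $\rho^q\nu(\Theta_q)$. Thus \eqref{Z} yields
\begin{equation}\label{iso}
|(\delta_\rho\Theta)^X(p)|\lesssim\rho^{q+1/2}.
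\end{equation}

\emph{Step 3.} For $g\in F$ and $y$ near $p$, let $y\cdot g$ be the image of $y$ under the time-one flow of $(\delta_\rho\log g)^X$. It is uniformly Lipschitz in $y$ for bounded $g$. We recall two standard expansions (see \cite{Str}), which are uniform for bounded $g$, $g'$ and $\|v\|_{L^1}$:
\begin{itemize}
\item the horizontal curve issuing from $y$ with control $\rho v$ ends at $y\cdot S(v)+O(\rho^{q+1})$;
\item $(y\cdot g)\cdot g'=y\cdot(gg')+O(\rho^{q+1})$.
\end{itemize}
By \eqref{iso} and Gronwall's lemma, $p\cdot e^\Theta=p+O(\rho^{q+1/2})$. Consequently
\[
\gamma(a+\rho)=(p\cdot e^\Theta)\cdot\big(e^mS(\tilde u)\big)+O(\rho^{q+1})
=p\cdot\big(e^mS(\tilde u)\big)+O(\rho^{q+1/2}).
\]

By homogeneity of $F$, there is a control $v$ with $S(v)=e^m$ and
\[
\|v\|_{L^1}\lesssim|m_1|+|m_2|^{1/2}\lesssim\rho^{1/4}.
\]
Let $\sigma$ start at $p$ and follow $\rho v$ and then $\rho\tilde u$. It ends within $O(\rho^{q+1/2})$ of $\gamma(a+\rho)$. Lemma \ref{far} gives
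\[
\rho\le\rho\|\tilde u\|_{L^1}+C\rho^{5/4}+C\rho^{1+1/(2q)},
\]
and the claim follows since $\|\tilde u\|_{L^1}\le\|\tilde u\|_{L^2}$.
\end{proof}

The third correction changes the area at a linear cost in energy. It is a simple form of \cite[Lemma 3.4]{LL}.

\begin{lemma}\label{area}
Let $v:[0,1]\to W$ be bounded and let $\omega\in\Lambda^2W$. There is a bounded $\tilde v:[0,1]\to W$ with the same mean as $v$ such that
\[
\A(\tilde v)=\A(v)+\omega,\qquad\|\tilde v\|^2_{L^2}\le\|v\|_{L^2}^2+C(r)|\omega| .
\]
\end{lemma}

\begin{proof}
Treating one basis bivector at a time, we may assume that $\omega=c\,e\wedge e'$, with $c>0$ and $e,e'\in W$ orthonormal. Let $f$ be a $1$-periodic trigonometric polynomial with mean zero and degree at most $2r+1$, and let $g$ be its primitive with mean zero. Such $f$ form a space of dimension $4r+2$. We can therefore choose $f$ so that $\|g\|_{L^2}=1$ and both $f$ and $g$ are orthogonal to all components of $v$ and of $V$. Then $\|f\|_{L^2}\le2\pi(2r+1)$.

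Put $\phi:=\sqrt c\,(fe+ge')$ and $\tilde v:=v+\phi$. Integration by parts gives
\[
\A(\tilde v)=\A(v)+\int_0^1V\wedge\phi\,dt+\A(\phi)=\A(v)+c\Big(\int_0^1g^2\,dt\Big)e\wedge e' .
\]
Moreover $\|\tilde v\|_{L^2}^2=\|v\|_{L^2}^2+c(\|f\|_{L^2}^2+1)$.
\end{proof}

\section{Proof of the main result}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $K\subseteq I$ be a short interval. Define $\rho$ by $|K|=\rho^{1+1/(6q)}$, and choose $J=[a,a+\rho]$ with $K\subseteq J\subseteq I$. After rescaling $J$ to $[0,1]$, the interval $K$ becomes an interval $K'$ of length $\theta:=\rho^{1/(6q)}$. The error in Proposition \ref{red} is $C\theta^3$.

Write $v:=\pi u^J$. Since $|u^J|=1$ a.e., Proposition \ref{red} with $\tilde u=v$ gives
\begin{equation}\label{perp}
\|u^J-v\|_{L^2}^2=1-\|v\|_{L^2}^2\lesssim\theta^3 .
\end{equation}

We now cut the curve. Let $v'$ be obtained from $v$ by replacing it on $K'$ by its mean over $K'$, and set $G:=\|v-v'\|_{L^2}^2$. Then $v'$ has the same mean as $v$, and $\|v'\|_{L^2}^2\le1-G$. The primitive $\Phi(t)=\int_0^t(v-v')$ is supported in $K'$ and satisfies $|\Phi|\le(\theta G)^{1/2}$. Hence
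\[
|\A(v)-\A(v')|=\frac12\Big|\int_{K'}\Phi\wedge(v+v')\,dt\Big|\lesssim\theta^{3/2}G^{1/2}.
\]
Restore the area with Lemma \ref{area}, and apply Proposition \ref{red} to the resulting control. We find
\[
1-C\theta^3\le1-G+C\theta^{3/2}G^{1/2},
\]
so that $G\lesssim\theta^3$. Together with \eqref{perp}, this gives
\[
\Exc(\gamma;K)^2\le\theta^{-1}\big(G+\|u^J-v\|_{L^2}^2\big)\lesssim\theta^2=|K|^{2/(6q+1)} .
\]
By Campanato's characterization of H\"older functions, $u$ agrees a.e.\ on $I$ with a function of class $C^{1/(6q+1)}$. Since $q\le s$ and $\dot\gamma=\sum_iu_iX_i(\gamma)$, the theorem follows.
\end{proof}

\section{A minimizer with discontinuous velocity}\label{sec:ex}

We first construct the example in $\R^4$, with coordinates $(x,y,z,w)$. Its projection to the $(x,y)$-plane is a line interrupted by infinitely many small loops. Each loop is the cheapest way of producing a given decrease of $z$. The coordinate $w$ checks the value of $z$ between consecutive loops, which prevents a competitor from merging them.

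The use of a nonnegative integrand as a constraint goes back to \cite{LS}, and underlies \cite{CJMRSSS,CLN1,CLN2}. The loop is Euler's soliton, whose minimality in the Engel group is known \cite{ArS}. The calibration in Lemma \ref{sol} is of the kind used in \cite{BM}.

\subsection{The loop}
For a planar curve $c=(x,y)$ of unit speed, set
\[
E(c):=\int(1-\dot x)\,dt,\qquad\zeta(c):=-\int y^2\dot x\,dt .
\]
The \emph{soliton of height $h$} is the unit speed curve
\[
\sigma_h(t):=\big(t-h\tanh(2t/h),\ h\sech(2t/h)\big),\qquad t\in\R .
\]
Its velocity is $(-1,0)$ at the apex $t=0$. For $|x|\ge h$ it is a graph $y=G_h(x)$, with $|G_h^{(l)}(x)|\le C_lh^{1-l}e^{-2|x|/h}$. Along it,
\[
z:=\int_0^ty^2\dot x\,dt=-\frac h6\tanh(2t/h)\,(h^2+2y^2).
\]
It follows that $E(\sigma_h)=2h$, $\zeta(\sigma_h)=h^3/3$, and
\begin{equation}\label{alg}
36z^2+4y^6-3h^4y^2=h^6 .
\end{equation}

\begin{lemma}\label{sol}
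Let $c$ be a unit speed curve on a compact interval or on $\R$, with $y\to0$ at both ends. Assume that the integrals $E=E(c)$ and $\zeta=\zeta(c)$ converge absolutely and that $\zeta>0$. Let $H:=\max|y|$. There is a unit vector field $\mathbf n$ along $c$, with $\mathbf n_1=1-2y^2/H^2$, such that
\begin{equation}\label{cal}
E=\frac{4H}3+\frac{2\zeta}{H^2}+d,\qquad d:=\frac12\int|\dot c-\mathbf n|^2\,dt .
\end{equation}
Moreover, for every $h>0$,
\begin{equation}\label{cal2}
E\ge2h-6h^{-2}|\zeta-h^3/3|+d .
\end{equation}
\end{lemma}

\begin{proof}
By symmetry, assume that $y(t_*)=H$. Let $\mathbf n_2:=\pm(1-\mathbf n_1^2)^{1/2}$, with the sign $+$ before $t_*$ and $-$ after $t_*$. Then
\[
\int\mathbf n_2\dot y\,dt=2\int_0^H\frac{2y}H\Big(1-\frac{y^2}{H^2}\Big)^{1/2}dy=\frac{4H}3 .
\]
Integrating $\frac12|\dot c-\mathbf n|^2=1-\dot x+2y^2\dot x/H^2-\mathbf n_2\dot y$ gives \eqref{cal}. Minimizing over $H$ gives $E\ge2(3\zeta)^{1/3}+d$. Finally, $2(3\zeta)^{1/3}\ge\min\{2h,6\zeta/h^2\}$, and \eqref{cal2} follows.
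\end{proof}

\subsection{The structure}
For $j\in\mathbb Z$, \emph{block $j$} is the interval $[2^{-j-1},2^{-j}]$. Let $x_j$ be its center and $R_j:=2^{-j-5}$. On block $j$ we use the coordinate $\xi:=(x-x_j)/R_j\in[-8,8]$. For $l\in\{1,3,5,6\}$, let $\varphi_l:(0,\infty)\to[0,1]$ be given on every block by one fixed smooth function of $\xi$, equal to $0$ for $|\xi|\le l$ and to $1$ for $|\xi|\ge l+1$.

Set $\eps(x):=\exp(-\log^2x)$ for $x>0$ and $\eps(x):=0$ for $x\le0$. Put $h_j:=e^{-j^3}$, and let $j_0$ be a large integer to be chosen.

We define a planar curve $c_0$ from $(-2^{-j_0},0)$ to $(2^{-j_0+1},0)$. In each block $j\ge j_0$, it is the translate $(x_j,0)+\sigma_{h_j}$ for $|\xi|\le5$, and the graph of $(1-\varphi_5(x))G_{h_j}(x-x_j)$ for $|\xi|\ge5$. Elsewhere it follows the $x$-axis. Along $c_0$ we define $z$ by $\dot z=y^2\dot x$, starting from $z=0$.

Outside the sets $|\xi|<1/2$ in the blocks $j\ge j_0$, the curve is a graph $y=g(x)$, $z=z_0(x)$. We extend $g$ and $z_0$ as constants beyond its endpoints. On block $j$, all derivatives of $g$ are $O(h_j^K)$ for every $K$. In particular, if $E_j$ and $\zeta_j$ denote the values of $E$ and $\zeta$ for the part of $c_0$ in block $j$, then
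\begin{equation}\label{tails}
E_j=2h_j+O(h_j^{30}),\qquad\zeta_j=h_j^3/3+O(h_j^{30}).
\end{equation}

Let $z_j=O(h_j^3)$ be the value of $z$ at the $j$-th apex. Define
\[
Q:=36z^2+4y^6+A_1(x)z+A_2(x)y^2+A_3(x).
\]
Here $A_1:=-72z_j(1-\varphi_1)$ and $A_2:=-3h_j^4(1-\varphi_1)$ on block $j\ge j_0$, and both vanish elsewhere. The function $A_3$ is determined by requiring $Q=0$ along the curve. This is consistent: for $|\xi|\le1$, identity \eqref{alg} shows that the constant $A_3=36z_j^2-h_j^6$ works, and elsewhere the curve is a graph. On block $j$, every derivative of $A_1,A_2,A_3$ is $O(2^{-jK})$ for every $K$. Hence $Q$ is smooth on $\R^3$.

Writing $Y:=y-g(x)$ and $Z:=z-z_0(x)$, define the smooth function
\[
V:=(aY)^6+(\chi^3Z)^2,\qquad a:=\eps^2\varphi_3,\qquad\chi:=\eps^2\varphi_6 .
\]
Where $\chi>0$, we have $\chi\le a$, $g=0$ and $z_0'=0$.

The distribution is spanned by
\[
\partial_x+y^2\partial_z+(V+Q^{20})\partial_w\qquad\text{and}\qquad\partial_y ,
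\]
and it carries the smooth metric
\[
(1+Q^2)(dx^2+dy^2)+\eps\varphi_1\,(dy-g'\,dx)^2 .
\]
We take $X_1,X_2$ to be an orthonormal frame. The function $V+Q^{20}$ is a polynomial in $y$ of degree $120$ with constant leading coefficient. Bracketing repeatedly with $\partial_y$ therefore produces $\partial_w$ and $\partial_z$, so H\"ormander's condition holds. Also $\dim\D^2(0)=2$.

Let $\gamma_0$ be the horizontal lift of $c_0$ with the above $z$ and with $w\equiv0$. Its length is the Euclidean length of $c_0$. Its planar velocity is $(-1,0)$ at each apex and $(1,0)$ at the ends of each block. So the velocity is discontinuous at the origin.

\subsection{Minimality}

\begin{proposition}\label{min}
If $j_0$ is large enough, then $\gamma_0$ is a length minimizer.
\end{proposition}

\begin{proof}
Let $\gamma$ be horizontal, with the same endpoints as $\gamma_0$ and with $L(\gamma)\le L(\gamma_0)$. Parametrize it on $[0,T]$ so that $c=(x,y)$ has unit Euclidean speed. For large $j_0$, the quantities $T,|x|,|y|,|z|$ and $|Q|$ are small. Put
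\[
v:=\dot y-g'\dot x,\qquad\Pi:=\int_0^T(Q^2+\eps\varphi_1v^2)\,dt,\qquad\mathcal V:=\int_0^TV\,dt .
\]
Then $L(\gamma)\ge T+\Pi/4$ and $\mathcal V\le1$. We prove the following.

\medskip
\emph{Claim.} There is an absolute constant $C_0$ such that, for every $\kappa\in(0,1)$ and $j_0\ge j_0(\kappa)$, if $0<b\le1$ and $\mathcal V\le b^7$, then
\[
L(\gamma_0)-L(\gamma)\le5\kappa b\qquad\text{and}\qquad\mathcal V\le C_0\kappa b^7 .
\]

Choosing $\kappa$ with $C_0\kappa\le2^{-7}$, we can apply the Claim with $b=1,\frac12,\frac14,\dots$ in turn, and obtain $L(\gamma)=L(\gamma_0)$.

Below, implicit constants are absolute. The symbol $\Lambda$ stands for a quantity bounded by $Ce^{Cj^2}$. For any $\theta>0$, $\Lambda h_j^\theta$ is smaller than any fixed multiple of $2^{-j}$ once $j$ is large.

\medskip
\emph{Step 1: pointwise bounds.} We use an elementary peak estimate, as in \cite[Lemma 2.7]{CLN2}. If $f\ge0$ vanishes at time $0$, and is $\ell$-Lipschitz since the last time before $t$ at which it was equal to $f(t)/2$, then $f(t)^{p+1}\le C_p\,\ell\int f^p$.

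With $f=|Q|$ and $p=2$, this gives $|Q|^3\lesssim\Pi$. Hence
\begin{equation}\label{Q}
\int_0^TQ^{20}\,dt\lesssim\Pi^7 .
\end{equation}
Where $\chi>0$ we have $\dot Z=y^2\dot x$, as well as
\[
\chi^5Z^2\le V^{5/6}|Z|^{1/3},\qquad\chi^6|Z|y^2\le\chi V^{5/6}.
\]
It follows that, for $x>0$,
\[
\Big|\frac{dV}{dt}\Big|\lesssim(a+|a'|+|\chi'|)V^{5/6}\lesssim\eps^2\,\frac{|\log x|}x\,V^{5/6}.
\]
Let $\eps_j:=\eps(2^{-j-2})$, the minimum of $\eps$ on blocks $j-1,j,j+1$. The Lipschitz constant of $V^{1/6}$ along $\gamma$ is $O(1)$ everywhere, and is $O(\eps_j^{7/6})$ while $x$ lies in blocks $j-2,\dots,j+2$. As long as $V>0$, the abscissa cannot cross the center of a block. The peak estimate with $f=V^{1/6}$ and $p=6$ therefore gives
\begin{equation}\label{V}
V\lesssim b^6\ \text{ always},\qquad V\lesssim\eps_jb^6\ \text{ if $x$ lies in blocks }j-1,j,j+1 .
\end{equation}

\medskip
\emph{Step 2: checkpoints.} For $j\ge j_0$, let $U_j:=[x_j+4R_j,\,x_{j-1}-4R_{j-1}]$. Consider the first time at which $x=\max U_j$, and the last earlier time at which $x=\min U_j$. Between these two times, $x\in U_j$ and $a=\eps^2$. In this time interval, consider the first passage of $x$ through each level in $U_j$. Since $|\dot x|\le1$, every subinterval of $U_j$ of length at least $R_j$ contains a level at whose first passage $V\le b^7/R_j$.

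We choose three such passage times $t_j^+<t_j<t_{j-1}^-$. Their levels satisfy, respectively, $\xi\in[4,5]$ in block $j$, $\xi\in[7,8]$ in block $j$, and $\xi\in[-5,-4]$ in block $j-1$. Then $t_{j+1}<t_j^-<t_j^+<t_j$. Set $I_j:=[t_{j+1},t_j]$, and call $[t_{j+1},t_j^-]$ and $[t_j^+,t_j]$ its \emph{outer parts}. By the choice of the times,
\begin{equation}\label{mis1}
|Y|\le\Lambda b^{7/6}\ \text{ at }t_{j+1},t_j^\pm,t_j,\qquad|Z|\le\Lambda b^{7/2}\ \text{ at }t_{j+1},t_j .
\end{equation}
On the outer parts, $\int Y^6\,dt\le\Lambda b^7$ and $\dot Z=(y^2-g^2)\dot x$. So
\begin{equation}\label{mis2}
\int_{\text{outer parts}}|Y|\,dt\le\Lambda b^{7/6},\qquad|Z(t_j^\pm)|\le\Lambda b^{7/6}.
\end{equation}

\medskip
\emph{Step 3: length in one block.} Let $j_1\ge j_0$ be the least index with $h_{j_1}\le\kappa b$. Fix $j_0\le j<j_1$, and write $h=h_j$, so that $b<h/\kappa$. Let $e_j:=E(c|_{I_j})$. We define a curve $\tilde c$ and a number $d_j\ge0$ such that
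\begin{equation}\label{block}
e_j\ge E_j+d_j-\kappa2^{-j}b .
\end{equation}

Suppose first that $b\ge h^{20}$. Let $\tilde c$ be $c|_{I_j}$, joined to the $x$-axis at both ends by vertical segments. By \eqref{tails} and \eqref{mis1},
\[
E(\tilde c)=e_j+O(\Lambda b^{7/6}),\qquad\zeta(\tilde c)=h^3/3+O(\Lambda b^{7/2}+h^{30}).
\]
In particular $\zeta(\tilde c)\ge h^3/6$. Let $d_j$ be the number $d$ that Lemma \ref{sol} assigns to $\tilde c$. Then \eqref{block} follows from \eqref{cal2}, because the total error is
\[
O\big(\Lambda b^{7/6}+\Lambda b^{7/2}h^{-2}+h^{28}\big)=O\big(\Lambda\kappa^{-5/2}h^{1/6}\big)\,b .
\]

Suppose now that $b<h^{20}$. Let $\tilde c$ consist of $c|_{[t_j^-,t_j^+]}$, joined by vertical segments to the two infinite tails of $(x_j,0)+\sigma_h$ beyond the abscissae $x(t_j^\pm)$. At these abscissae $c_0$ agrees with the soliton. By \eqref{mis1} and \eqref{mis2},
\[
\zeta(\tilde c)=h^3/3+O(\Lambda b^{7/6})\ge h^3/6 .
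\]
Moreover, up to $O(\Lambda b^{7/6})$, the number $E(\tilde c)-2h$ is the difference between $E(c|_{[t_j^-,t_j^+]})$ and the value of $E$ on the corresponding arc of $c_0$.

On each outer part, let $\tau:=(1,g')/\sqrt{1+g'^2}$, a function of $x$. Then $\tau\cdot\dot c=\sqrt{1+g'^2}\,\dot x+\tau_2\dot Y$. So there the difference between the values of $E$ on $c$ and on the corresponding arc of $c_0$ equals
\[
\frac12\int|\dot c-\tau|^2\,dt+\big[\tau_2Y\big]-\int\tau_2'Y\dot x\,dt=\frac12\int|\dot c-\tau|^2\,dt+O(\Lambda b^{7/6}).
\]
Let $d_j$ be the number $d$ of $\tilde c$ plus the two integrals $\frac12\int|\dot c-\tau|^2\,dt$. Then \eqref{block} follows from \eqref{cal2}, since the total error is $O(\Lambda b^{7/6}h^{-2})=O(\Lambda h^{4/3})\,b$.

\medskip
\emph{Step 4: total length.} Let $e_*$ be the integral of $1-\dot x$ over $[0,t_{j_1}]\cup[t_{j_0},T]$. The curves $c$ and $c_0$ have the same increment of $x$, and $\sum_{j\ge j_1}E_j\le4\kappa b$. Hence
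\[
L(\gamma_0)-L(\gamma)+e_*+\sum_{j_0\le j<j_1}(e_j-E_j)+\frac\Pi4\le4\kappa b .
\]
Together with \eqref{block}, this yields
\begin{equation}\label{tot}
L(\gamma_0)-L(\gamma)+e_*+\sum_{j_0\le j<j_1}d_j+\frac\Pi4\le5\kappa b ,
\end{equation}
which contains the first assertion of the Claim. It also yields $e_j\le E_j+5\kappa b\lesssim h_j$ for $j_0\le j<j_1$. Since $h_j$ is much smaller than $R_j$, the abscissa stays in blocks $j-1,j,j+1$ during $I_j$.

\medskip
\emph{Step 5: backward motion.} Let $\mathcal B:=\{t:\dot x<1/4,\ V>0\}$. We show that, for $j_0\le j<j_1$,
\begin{equation}\label{bad}
|\mathcal B\cap I_j|\lesssim d_j+\int_{I_j}\varphi_1v^2\,dt .
\end{equation}
In the second case of Step 3, the outer parts contribute $O(d_j)$, because $\tau_1\ge1/2$. It remains, in both cases, to consider the arc common to $c$ and $\tilde c$. Let $H,\mathbf n,d$ be given by Lemma \ref{sol} for $\tilde c$, and write $h=h_j$. Since $E(\tilde c)\lesssim h$ and $\zeta(\tilde c)\ge h^3/6$, identity \eqref{cal} gives $H\gtrsim h$ and $d\lesssim h$.

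Where $|y|\le H/2$ we have $\mathbf n_1\ge1/2$. So the times in $\mathcal B$ with $|y|\le H/2$ also contribute $O(d_j)$. If there are no others, \eqref{bad} is proved.

Otherwise, there is a time $t$ at which $V>0$ and $|y|>H/2$. On the set $\{|y|\ge H/4\}$ we have $\mathbf n_1\le7/8$. Therefore this set has measure $O(E(\tilde c)+d)=O(h)$ along $\tilde c$. Within a time $O(h)$ after $t$, the curve $\tilde c$ must then cross the band $H/4\le|y|\le H/2$, and the crossing lasts at least $H/4$.

The crossing belongs to $c$, because $|y|=o(h)$ on the parts added in Step 3. During it $\varphi_1=1$, because $|\xi|>3$ at time $t$ and $h=o(R_j)$. In the band, $|\mathbf n_2|\ge\sqrt{15}/8$, while $|g'|\le1/8$. Hence $|v|+|\dot c-\mathbf n|\ge1/3$ during the crossing. So the right-hand side of \eqref{bad} is $\gtrsim h$, whereas the left-hand side is at most $\frac43e_j\lesssim h$. This proves \eqref{bad}.

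\medskip
\emph{Step 6: the last coordinate.} By \eqref{V}, \eqref{bad} and \eqref{tot},
\[
\int_{\mathcal B}V\,dt\lesssim b^6\Big(e_*+\sum_{j_0\le j<j_1}\eps_j\Big(d_j+\int_{I_j}\varphi_1v^2\,dt\Big)\Big)
\lesssim b^6\Big(e_*+\sum_{j_0\le j<j_1}d_j+\Pi\Big)\lesssim\kappa b^7 .
\]
Since $w(T)=w(0)$,
\[
0=\int_0^T(V+Q^{20})\dot x\,dt\ge\frac{\mathcal V}4-\frac54\int_{\mathcal B}V\,dt-\int_0^TQ^{20}\,dt .
\]
By \eqref{Q} and \eqref{tot}, the last integral is $O(\kappa^7b^7)$. Thus $\mathcal V\lesssim\kappa b^7$, and the Claim is proved.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Proposition \ref{min} settles the case $(r,k,n)=(2,2,4)$. In general, write $(y_1,y_2)=(x,y)$ and add the following coordinates:
\begin{itemize}
\item free horizontal coordinates $y_3,\dots,y_r$, adding $dy_3^2+\dots+dy_r^2$ to the metric;
\item for $k-r$ distinct pairs $i<l$, coordinates $a_{il}$ with $\dot a_{il}=y_i\dot y_l$;
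\item for $1\le i\le n-k-2$, coordinates $w_i$ with $\dot w_i=y^{120+i}\dot x$.
\end{itemize}
The functions $y^2$, $V+Q^{20}$ and $y^{120+i}$ are polynomials in $y$ of distinct degrees, with constant leading coefficients. So the brackets of length at least three span $\partial_z,\partial_w,\partial_{w_i}$. Modulo these fields, the brackets of length two span the $\partial_{a_{il}}$. Thus H\"ormander's condition holds, and $\dim\D^2(0)=k$.

The projection to $\R^4$ sends horizontal curves to horizontal curves and does not increase length. The lift of $\gamma_0$ through $0$ with $y_3=\dots=y_r=0$ has the same length as $\gamma_0$. It is therefore a length minimizer, and its velocity is discontinuous at $0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABB} A.~Agrachev, D.~Barilari, U.~Boscain, \emph{A comprehensive introduction to sub-Riemannian geometry}, Cambridge University Press, 2020.

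\bibitem{AS} A.~Agrachev, Yu.~Sachkov, \emph{Control theory from the geometric viewpoint}, Springer, 2004.

\bibitem{ArS} A.~Ardentov, Yu.~Sachkov, \emph{Cut time in sub-Riemannian problem on Engel group}, ESAIM Control Optim. Calc. Var. 21 (2015).

\bibitem{BCJPS} D.~Barilari, Y.~Chitour, F.~Jean, D.~Prandi, M.~Sigalotti, \emph{On the regularity of abnormal minimizers for rank 2 sub-Riemannian structures}, arXiv:1804.00971.

\bibitem{BFPR} A.~Belotto da Silva, A.~Figalli, A.~Parusi\'nski, L.~Rifford, \emph{Strong Sard conjecture and regularity of singular minimizing geodesics for analytic sub-Riemannian structures in dimension 3}, Invent. Math. 229 (2022).

\bibitem{BM} A.~Bravo-Doddoli, R.~Montgomery, \emph{Geodesics in jet space}, arXiv:2109.13835.

\bibitem{CLN1} N.~Cavallucci, E.~Le Donne, S.~Nicolussi Golo, \emph{Carnot geodesics with H\"older controls}, arXiv:2610.38481.

\bibitem{CLN2} N.~Cavallucci, E.~Le Donne, S.~Nicolussi Golo, \emph{Carnot geodesics with arbitrarily small H\"older exponents}, arXiv:2612.24841.

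\bibitem{CJMRSSS} Y.~Chitour, F.~Jean, R.~Monti, L.~Rifford, L.~Sacchelli, M.~Sigalotti, A.~Socionovo, \emph{Not all sub-Riemannian minimizing geodesics are smooth}, arXiv:2501.18920.

\bibitem{HL} E.~Hakavuori, E.~Le Donne, \emph{Non-minimality of corners in subriemannian geometry}, Invent. Math. 206 (2016).

\bibitem{LL} E.~Le Donne, L.~Lokutsievskiy, \emph{Besov regularity of sub-Riemannian geodesics}, arXiv:2612.40026.

\bibitem{LPS} E.~Le Donne, N.~Paddeu, A.~Socionovo, \emph{Metabelian distributions and sub-Riemannian geodesics}, arXiv:2405.14997.

\bibitem{LM} G.~P.~Leonardi, R.~Monti, \emph{End-point equations and regularity of sub-Riemannian geodesics}, Geom. Funct. Anal. 18 (2008).

\bibitem{LS} W.~Liu, H.~Sussmann, \emph{Shortest paths for sub-Riemannian metrics on rank-two distributions}, Mem. Amer. Math. Soc. 118 (1995).

\bibitem{LZ} L.~Lokutsievskiy, M.~Zelikin, \emph{Derivatives of sub-Riemannian geodesics are $L_p$-H\"older continuous}, arXiv:2203.04956.

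\bibitem{MPV} R.~Monti, A.~Pigati, D.~Vittone, \emph{Existence of tangent lines to Carnot--Carath\'eodory geodesics}, arXiv:1609.07261.

\bibitem{NSW} A.~Nagel, E.~M.~Stein, S.~Wainger, \emph{Balls and metrics defined by vector fields I: Basic properties}, Acta Math. 155 (1985).

\bibitem{RSS} T.~Rossi, A.~J.~A.~Schiavoni Piazza, A.~Socionovo, \emph{Interior singularity and branching of geodesics in real-analytic sub-Riemannian manifolds}, arXiv:2603.23068.

\bibitem{Str} R.~S.~Strichartz, \emph{The Campbell--Baker--Hausdorff--Dynkin formula and solutions of differential equations}, J. Funct. Anal. 72 (1987).

\end{thebibliography}

\end{document}
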